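# Closed orbits and McMullen polynomials for all free-by-cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the mapping torus of an arbitrary automorphism, or injective endomorphism, of a finitely generated free group. To each component of the BNS invariant of $G$ we attach a canonical polynomial that computes the stretch factors of all monodromies in the component. Earlier constructions required an expanding irreducible train track map. We also compute the expansion factor of every exponential stratum of every such monodromy, and its characteristic polynomial up to cyclotomic factors. These results follow from a rigidity theorem: with finitely many exceptions, the closed orbits in each exponential stratum depend only on the component.

## 1. Introduction

A *splitting* of a group $G$ is a decomposition
$$G=\langle F,t\mid t^{-1}at=\phi(a),\ a\in F\rangle,$$
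where $F$ is a finitely generated free group and the *monodromy* $\phi\colon F\to F$ is injective. Its *class* is the homomorphism $u\colon G\to\mathbb Z$ with $u(F)=0$ and $u(t)=1$. Its *stretch factor* is
$$\lambda(\phi)=\lim_{n\to\infty}\max_a|\phi^n(a)|^{1/n},$$
where $a$ runs over a basis of $F$.

Let $\Sigma(G)\subset\operatorname{Hom}(G,\mathbb R)\smallsetminus\{0\}$ be the Bieri–Neumann–Strebel invariant, viewed as an open cone. If $G$ has a splitting, then the classes of splittings are exactly the primitive integral points of $\Sigma(G)$ [BNS, GMSW].

Write $H=H_1(G;\mathbb Z)/\text{torsion}$ multiplicatively. For $Q=\sum a_hh\in\mathbb Z[H]$ and an integral class $u$, put
$$Q^{(u)}(x)=\sum a_hx^{-u(h)},$$
and let $|Q^{(u)}|$ be the largest modulus of a root. This differs from the convention of [AHR] by $h\mapsto h^{-1}$. If $a_1=1$, put
$$\mathcal T(Q)=\{v: v(h)>0\text{ whenever }h\ne1\text{ and }a_h\neq0\}.$$
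When nonempty, this is the cone dual to the vertex $1$ of the Newton polytope of $Q$.

### Previous results

Suppose $\phi$ is an automorphism represented by an **expanding irreducible train track map**.

* Algom-Kfir, Hironaka and Rafi [AHR, Theorem A] construct a canonical minimal polynomial, an analogue of McMullen's Teichmüller polynomial [Mc]. It computes stretch factors on the cones introduced in [DKL1].
* Dowdall, Kapovich and Leininger [DKL2] construct a polynomial, depending on the train track map, that computes stretch factors on the whole component of $\Sigma(G)$ containing $u$. They show that this component is dual to a vertex of the Newton polytope.
* For fully irreducible $\phi$, Dowdall, Gupta and Taylor [DGT] relate this polynomial to the Alexander polynomial.

For arbitrary automorphisms, Dowdall, Guerch, Gupta, Mutanguha and Uyanik [DGGMU] recently proved that the poset of attracting lamination orbits is an invariant of $G$. In particular, any two splittings with surjective monodromy have the same number of exponential strata. That result concerns the poset, not the expansion factors.

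### New results

We first remove every hypothesis on the monodromy.

**Theorem 1.** *Let $G$ be any group with a splitting, and let $C$ be any component of $\Sigma(G)$. Either every splitting with class in $C$ has stretch factor $1$, or there is $\Theta\in\mathbb Z[H]$, depending only on $(G,C)$, with the following properties.*

1. *$\Theta$ has constant term $1$, and $C\subset\mathcal T(\Theta)$.*
2. *For every splitting with class $u\in C$ and monodromy $\phi$, the number $\lambda(\phi)$ is a root of $\Theta^{(u)}$, and $\lambda(\phi)=|\Theta^{(u)}|>1$.*
3. *The function $u\mapsto\log|\Theta^{(u)}|$ extends to a function $L$ on $\mathcal T(\Theta)$ that is homogeneous of degree $-1$ and is a maximum of finitely many real analytic functions. The function $1/L$ is concave, so $L$ is convex. Moreover $L\to\infty$ at $\partial\mathcal T(\Theta)$.*
4. *If $Q\in\mathbb Z[H]$ and $Q^{(u)}(\lambda(\phi))=0$ for all splittings as in (2), then $\Theta$ divides $Q$.*

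Section 7 shows that $L$ need not be differentiable and that $C$ can be strictly smaller than $\mathcal T(\Theta)$. Neither happens in the irreducible case. We state minimality in terms of roots because the largest modulus cannot distinguish $Q(x)$ from $Q(-x)$.

The next theorem also treats the strata that do not realize the stretch factor. It is stated for *taut* graph maps, defined in Section 2. Every relative train track map is taut, and every monodromy has a taut representative. The *cycle polynomial* of a stratum $E$ is $\theta_E=\det(I-W_E)$, where $W_E$ is its $H$-labelled transition matrix (Section 6).

**Theorem 2.** *There is a finite unordered list $P_1,\dots,P_k\in\mathbb Z[H]$, with distinguished irreducible factors $\Theta_i\mid P_i$, that depends only on $(G,C)$ and has the following property. Every taut representative of every splitting with class $u\in C$ has exactly $k$ exponential strata, and they can be numbered $E_1,\dots,E_k$ so that:*

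1. *$\theta_{E_i}$ is $P_i$ times a product of divisors of binomials $1-h$ with $h\ne1$. The characteristic polynomial of the transition matrix of $E_i$ equals $P_i^{(u)}$ up to a unit $\pm x^j$ and cyclotomic factors.*
2. *The Perron–Frobenius eigenvalue of $E_i$ is $|\Theta_i^{(u)}|=e^{L_i(u)}$. Here $L_i$ is a positive real analytic function on $\mathcal T(\Theta_i)\supset C$, homogeneous of degree $-1$, with $1/L_i$ concave and $L_i\to\infty$ at $\partial\mathcal T(\Theta_i)$.*

For automorphisms, the numbers in (2) are the expansion factors of the attracting lamination orbits [BFH]. Part (1) adds to [AHR, DKL2] even in the irreducible case. It shows that the entire non-cyclotomic part of the cycle polynomial is canonical, whereas [AHR] proves this for one factor.

Both theorems come from the following analogue of Fried's theorem that a fibered face determines its pseudo-Anosov flow.

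**Theorem 3.** *Let $f,f'$ be taut representatives of two splittings whose classes lie in the same component of $\Sigma(G)$. There is a bijection $E\leftrightarrow E'$ between their exponential strata with the following property. After finitely many closed orbits are discarded, the closed orbits of $E$ and those of $E'$ represent the same conjugacy classes of $G$, each exactly once.*

To my knowledge, Theorem 1 is new outside the setting of [AHR, DKL2], and Theorems 2 and 3 have not appeared before beyond the cases described above.

### Method and credit

Section 3 shows that almost every closed orbit is alone in its conjugacy class. It adapts the analysis of Nielsen paths in [BH, BFH], and uses the description of Nielsen classes as conjugacy classes in the mapping torus [Ji].

Section 4 shows that a signed count of orbits is constant on $C$. The idea that this count is a trace of Novikov torsion comes from Fried, Geoghegan–Nicas, Pajitnov and Schütz [Fr, GN, Pa, Sc]. We prove directly the version we need.

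Section 5 matches the strata by a convexity argument in trees. Section 6 derives the polynomials, following [Mc, Appendix A] and [AHR]. No cross sections are constructed.

## 2. Taut maps and their orbits

A *graph map* $f\colon\Gamma\to\Gamma$ of a finite connected graph sends vertices to vertices and edges to edge paths, possibly trivial or unreduced. **Iterates are never tightened.** The map *represents* a splitting if $F$ is identified with the deck group of the universal cover $T$, and a lift $\tilde f$ satisfies $\tilde f(ax)=\phi(a)\tilde f(x)$.

The digraph $\mathcal D_f$ has one node for each cell (vertex or edge) of $\Gamma$. It has an arrow $x\to f(x)$ for each vertex $x$, and an arrow $e\to e'$ for each time $f(e)$ crosses the edge $e'$. An *orbit* is a closed directed path that is not a proper power, taken up to rotation.

A *stratum* is a set of edges of $\Gamma$ forming a strongly connected component of $\mathcal D_f$. There are three types:

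* a *zero* stratum contains no orbit;
* a *cyclic* stratum contains exactly one orbit;
* an *exponential* stratum contains infinitely many orbits, and its transition matrix has Perron–Frobenius eigenvalue $\lambda_E>1$.

Only finitely many orbits lie outside the exponential strata.

**Definition.** The map $f$ is *taut* if, for every stratum $E$, every edge $e$ of $T$ over $E$ and every $n\ge1$, the path $\tilde f^n(e)$ crosses no edge of $T$ over $E$ twice.

This condition is automatic for zero and cyclic strata. Relative train track maps are taut, because tightening $f^n(e)$ cancels no edge in the stratum of $e$ [BH, Lemma 5.8].

**Lemma 2.1.** *Every splitting has a taut representative.*

*Proof.* Automorphisms have relative train track representatives [BH, Theorem 5.12], and rank at most one is trivial.

In the remaining case we use Mutanguha's structure theorem [Mu]. It gives a cocompact simplicial $F$-tree $S$ with trivial edge stabilizers and a $\phi$-equivariant immersion $h\colon S\to S$. Some power of $\phi$ carries all vertex stabilizers into an elliptic free factor system that $\phi$ permutes up to conjugacy. Since $\phi$ is injective, it therefore induces isomorphisms between the vertex groups along each $h$-periodic cycle of vertex orbits.

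Equivariantly replace each vertex of $S$ by a tree on which its stabilizer acts freely and cocompactly, and choose equivariant maps between these trees covering $h$. Along each periodic cycle, choose all maps but one to be isomorphisms, with composite the lift of a relative train track map. Extend over the old edges by geodesics.

An iterate of an old edge crosses each old edge at most once, because $h^n$ is injective. The new edges form zero strata, or strata of the relative train track maps spread around the cycles. So the resulting map is taut. ∎

**Lemma 2.2.** *If $f$ is taut, then $\lambda(\phi)$ is the maximum of $1$ and the numbers $\lambda_E$.*

*Proof.* Call this maximum $\mu$, and fix a vertex $x$ of $T$. The length of the $\tilde f^n$-image of a fixed edge path grows at exponential rate at most $\mu$. Also
$$d(x,\phi^n(a)x)\le d(\tilde f^nx,\tilde f^n(ax))+2\sum_{j<n}d(\tilde f^jx,\tilde f^{j+1}x).$$
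Hence $\lambda(\phi)\le\mu$.

Conversely, choose representatives of the $F$-orbits of vertices. For a representative $y$ we have $\tilde f^n(ay)=\phi^n(a)\phi^{n-1}(b_1)\cdots b_ny'$, where $y'$ is a representative and the $b_i$ lie in a fixed finite set. So the distance between the ends of $\tilde f^n(e)$ grows at rate at most $\lambda(\phi)$. If $e$ lies over $E$, tautness shows that this distance is at least the number of directed paths of length $n$ in $E$ starting at the image of $e$. Hence $\lambda_E\le\lambda(\phi)$. ∎

### Labels

Choose an oriented lift $\tilde c$ of each cell $c$. Give the label $ta\in G$ to the arrow $c\to c'$ that comes from an occurrence of $a\tilde c'$ in $\tilde f(\tilde c)$. Multiply labels along paths. Paths of length $n$ from $c$ then correspond to occurrences of cells $a\tilde c'$, of the same dimension as $c$, in $\tilde f^n(\tilde c)$. The corresponding label is $t^na$. In particular, each orbit represents a conjugacy class of $G$.

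Let $G^+=\{t^na:n\ge1,\ a\in F\}$, and let $g=t^na$ act on $T$ by $g(x)=a^{-1}\tilde f^n(x)$. This is a right action of the semigroup $G^+$. For $b\in F$, the element $bgb^{-1}$ acts as $b\circ g\circ b^{-1}$.

Say that $g$ *fixes the cell* $c$ if $c$ is a vertex with $g(c)=c$, or an edge crossed by $g(c)$. If $f$ is taut, such a pair determines a closed path whose label is $F$-conjugate to $g$. Let $\gamma(g,c)$ be its underlying orbit. Then
$$\gamma(g,c)=\gamma(g^j,c)=\gamma(bgb^{-1},bc)\qquad(j\ge1,\ b\in F).$$

**Lemma 2.3.** *If $g,g'\in G^+$ are conjugate in $G$, then $t^{-i}gt^i$ and $t^{-j}g't^j$ are $F$-conjugate for some $i,j\ge0$. For taut $f$, each of the following properties passes from $g$ to $t^{-1}gt$ and to the $F$-conjugates of $g$:*

* *fixing a cell with a given orbit;*
* *mapping some component of the preimage of a given invariant subgraph into itself.*

*Proof.* The first assertion holds because every element of $G$ has the form $t^ibt^{-j}$ with $b\in F$ and $i,j\geq 0$. Both properties are clearly invariant under $F$-conjugation.

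Suppose $g$ labels a closed path whose first arrow has label $ta$. Then $a^{-1}(t^{-1}gt)a$ labels a rotation of that path, which handles the first property. For the second, use $(t^{-1}gt)\circ\tilde f=\tilde f\circ g$. ∎

## 3. Almost every orbit is isolated

In this section $f$ is taut.

**Proposition 3.1.** *All but finitely many orbits $\gamma$ have the following two properties.*

(a) *No positive power of $\gamma$ is conjugate in $G$ to a positive power of another orbit.*

(b) *Let $\Delta$ be an $f$-invariant subgraph containing all vertices. Suppose a positive power of $\gamma$ is conjugate to an element of $G^+$ that maps a component of the preimage of $\Delta$ into itself. Then $\gamma$ lies in $\Delta$.*

We call such orbits *isolated*.

Choose a filtration $\Gamma_0\subset\dots\subset\Gamma_m=\Gamma$ by invariant subgraphs, where $\Gamma_0$ is the vertex set and each step adds one stratum. Let $T_r$ be the preimage of $\Gamma_r$. Let $S_r$ be the forest obtained from $T_r$ by collapsing each component of $T_{r-1}$ to a vertex.

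The group $F$ acts freely on the oriented edges of $S_r$, with finitely many orbits. The map $\tilde f$ induces $h\colon S_r\to S_r$, and so $G^+$ acts on $S_r$.

Call $(g,x)$ *crowded* if $g\in G^+$ fixes the cell $x$ of $S_r$ and also fixes another cell in the same component. Call $(g,x)$ and $(g',x')$ *equivalent* if, for some $b\in F$, we have $x'=bx$ and the elements $g'$ and $bgb^{-1}$ have a common positive power.

**Lemma 3.2.** *There are finitely many equivalence classes of crowded pairs in $S_r$.*

*Proof.* Suppose $g$ and $g'$ both fix a given direction, or both fix two given distinct points of one component. Choose powers of them with equal $u$-values. These differ by an element of $F$ that fixes a direction or an arc, and is therefore trivial. Thus
$$g\text{ and }g'\text{ have a common positive power.}\tag{1}$$

If the $r$-th stratum is zero, then $h$ is constant on components and there are no crowded pairs.

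If it is cyclic, we may take $h$ to map edges isometrically onto edges. An element fixing two points then fixes the arc between them. So for a crowded pair $(g,x)$, the element $g^2$ fixes an oriented edge, and $x$ is that edge or its initial vertex. By (1) there are finitely many classes.

Now let the stratum be exponential, with eigenvalue $\lambda$. Metrize $S_r$ by a Perron–Frobenius eigenvector and make $h$ linear on edges. By tautness, $h^n$ embeds each edge and stretches it by $\lambda^n$. So a closed edge contains at most one fixed point of $g$, and an edge that is a fixed cell contains exactly one. If that point is an endpoint, then $g$ fixes the direction of the edge there.

Let $(g,x)$ be crowded, and let $p,p'$ be the fixed points of the two cells. Suppose that $p=p'$, or that $x$ is an edge with endpoint $p$. Then $g$ fixes a direction at a vertex, and $x$ is the vertex or the edge of that direction. By (1), these pairs form finitely many classes.

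Otherwise $p\neq p'$, and $x$ is the open cell containing $p$. Replace $p'$ by the first fixed point after $p$ on $[p,p']$. Call an arc *indivisible* if some element of $G^+$ fixes its endpoints and no interior point. By (1), it suffices to show that there are finitely many $F$-orbits of indivisible arcs.

*Step 1: the shape of an indivisible arc.* Call two distinct directions *matched* if some power of $h$ identifies them. A turn is *illegal* if its two directions are matched, and an arc is *legal* if it has no illegal turn. Illegal turns occur only at vertices. The map $h$ stretches a legal arc by $\lambda$ onto a legal arc.

Let $I=[p,p']$ be indivisible for $g$, and put $n=u(g)$. Cut $I$ at its illegal turns into legal arcs $I_0,\dots,I_k$. The path $g(I)$ tightens to $I$. So $I$ is a concatenation, in order, of possibly degenerate subarcs $J_j\subset g(I_j)$. These are legal and $I$ has $k$ illegal turns, so $J_j=I_j$.

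Thus $g(I_j)\supset I_j$, and each $I_j$ contains a fixed point. Hence $k\le1$. Since legal arcs are expanded, $k=1$.

Let $z$ be the vertex of the illegal turn. The same argument applied to $g^j$ gives
$$g^j[p,z]=[p,z]\cup[z,g^jz],\qquad g^j[p',z]=[p',z]\cup[z,g^jz].$$
So the two legs have a common length $\ell$, and $d(z,gz)=(\lambda^n-1)\ell$.

Parametrize the legs from $z$ as $\alpha,\alpha'\colon[0,\ell]\to S_r$. For each $s<\ell$, a power of $h$ identifies $\alpha|_{[0,s]}$ with $\alpha'|_{[0,s]}$. In particular, the forward directions of $\alpha$ and $\alpha'$ are matched at each time $s<\ell$. No power of $h$ identifies $\alpha(\ell)$ with $\alpha'(\ell)$, because these are distinct fixed points of $g$.

*Step 2: $\ell$ is bounded.* Since $\phi$ is injective, $\tilde f$ is a quasi-isometric embedding and so has bounded cancellation. This passes to $S_r$: there is a constant $c$ such that $h[y,y']$ lies within distance $c$ of $[hy,hy']$ for every arc $[y,y']$. By induction, $c(\lambda^n-1)/(\lambda-1)$ is such a constant for $h^n$. The distance from $gz$ to $I$ is $(\lambda^n-1)\ell$. Hence $\ell\le c/(\lambda-1)$.

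*Step 3: there are finitely many choices.* Let $d,d'$ be matched directions at points $y,y'$ of one component. Suppose $ad$ and $a'd'$ are also matched, where $a\in\operatorname{Stab}_F(y)$ and $a'\in\operatorname{Stab}_F(y')$. For large $j$, the elements $\phi^j(a)$ and $\phi^j(a')$ agree on the common $h^j$-image of $d$ and $d'$. So $a=a'$. If $y\ne y'$, this element fixes an arc and is trivial.

The directions at a point form finitely many orbits under its stabilizer. It follows that:

* there are finitely many $F$-orbits of illegal turns (take $y=y'$ and $a=1$);
* at two given distinct points of a component there are finitely many matched pairs of directions.

Up to $F$, there are therefore finitely many choices for the initial directions of $(\alpha,\alpha')$. The two paths are then determined until one of them reaches a vertex. At that time they are at distinct points, so there are finitely many ways to continue. By Step 2, the number of such times is bounded.

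If two indivisible arcs arise from the same sequence of choices, then one pair of legs is an initial part of the other. It cannot be a proper initial part, since its endpoints would then be identified by a power of $h$. So there are finitely many $F$-orbits of indivisible arcs. ∎

*Proof of Proposition 3.1.* Call an orbit *$r$-exceptional* if it equals $\gamma(g,c)$, where $c\subset T_r$ and the image pair $(g,\bar c)$ is crowded in $S_r$.

We use the following observation. Suppose $g$ fixes a cell $c$. Let $Z$ be either another fixed cell, or a $g$-invariant component of some $T_j$ that does not contain $c$. Let $r$ be least such that $c$ and $Z$ lie in one component of $T_r$. Their images in $S_r$ are distinct fixed cells, so $\gamma(g,c)$ is $r$-exceptional.

We show by induction on $r$ that there are finitely many $r$-exceptional orbits. Suppose $(g_1,c_1)$ and $(g_2,c_2)$ give equivalent crowded pairs in $S_r$. After conjugating and taking powers, we may assume $g_1=g_2$ and $\bar c_1=\bar c_2$. If $c_1=c_2$, the two orbits agree. Otherwise $c_1$ and $c_2$ lie in one component of $T_{r-1}$, and the observation shows that both orbits are $j$-exceptional for some $j<r$. So each of the finitely many classes in Lemma 3.2 contributes at most one new orbit.

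There are finitely many filtrations, and each $\Delta$ in (b) is a term of one of them. If (a) or (b) fails for $\gamma$, then Lemma 2.3 produces $g,c,Z$ as in the observation, with $\gamma=\gamma(g,c)$. So $\gamma$ is exceptional for some filtration. ∎

## 4. The signed count of orbits

For $v\ne0$, the Novikov ring $\Lambda_v$ consists of the integral series $\sum a_gg$ that have, for each $R$, only finitely many nonzero terms with $v(g)\le R$. We have $H_0(G;\Lambda_v)=0$, because $1-g$ is invertible when $v(g)>0$.

We use two standard facts about finitely generated groups. They also fix our sign convention.

* $v\in\Sigma(G)$ if and only if $H_1(G;\Lambda_v)=0$ [Si].
* A surjection $u\colon G\to\mathbb Z$ lies in $\Sigma(G)$ if and only if $G$ is an ascending HNN extension with finitely generated base $A\le\ker u$ and stable letter $s$, where $s^{-1}As\le A$ and $u(s)=1$ [BNS, Proposition 4.3].

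Complexes consist of free left modules, and matrices act on row vectors.

**Lemma 4.1.** *Let $K$ be a finitely generated free $\mathbb ZG$-complex in degrees $0,1,2$, with Euler characteristic zero. Suppose $\Lambda_v\otimes K$ has $H_0=H_1=0$. Then it is acyclic. Moreover, a single matrix of formal series is a chain contraction over $\Lambda_{v'}$ for all $v'$ near $v$.*

*Proof.* (Compare [Ko].) Choose $\delta_0,\delta_1$ over $\Lambda_v$ with $\partial_1\delta_0+\delta_1\partial_2=I$. Truncate them to matrices over $\mathbb ZG$, so that the square matrices
$$Q'=(\partial_1\ \ \delta_1),\qquad Q=\begin{pmatrix}\delta_0\\ \partial_2\end{pmatrix}$$
satisfy $Q'Q=I-N$, where $v>0$ on the finite support of $N$.

For large $s$, the substitution $g\mapsto e^{-sv(g)}g$ makes the $\ell^1$-norm of $N$ less than $1$. It thus makes $(\sum_jN^j)Q'$ a left inverse of $Q$ over $\ell^1(G)$. By Kaplansky's theorem, one-sided inverses of square matrices over the group von Neumann algebra, and hence over $\ell^1(G)$, are two-sided [Ka]. Comparing coefficients shows that $Q$ is invertible over $\Lambda_v$. So $\partial_2$ is injective, and the complex is acyclic.

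Now truncate a chain contraction to a matrix $\delta^\circ$ over $\mathbb ZG$ with $\partial\delta^\circ+\delta^\circ\partial=I-N'$, where $v>0$ on the support of $N'$. The matrix $N'$ commutes with $\partial$. So $\delta^\circ\sum_j(N')^j$ is a contraction for every $v'$ that is positive on this finite support. ∎

Let $f$ be any graph map, not necessarily taut, representing a splitting with class $u$. Give each edge arrow the sign $\pm1$ according to the orientation of the crossing, and give vertex arrows the sign $+1$. Let $M_0$ and $M_1$ be the matrices over $\mathbb ZG$ that sum the signed labels of the vertex arrows and of the edge arrows. Define
$$\iota_f=\sum_{n\ge1}\frac1n\left(\operatorname{tr}M_1^n-\operatorname{tr}M_0^n\right).$$
Here traces are viewed as functions on the conjugacy classes of $G$, by summing coefficients over each class. The $j$-th power of an orbit contributes $\pm1/j$ to its class.

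**Proposition 4.2.** *Let $f,f'$ represent splittings with classes $u,u'$ in the same component $C$ of $\Sigma(G)$.*

1. *The function $\iota_f-\iota_{f'}$ has finite support.*
2. *For $v\in C$ and $R\in\mathbb R$, only finitely many classes $\kappa$ satisfy $\iota_f(\kappa)\ne0$ and $v(\kappa)\le R$.*

*Proof.* The mapping torus $X$ of $f$ is aspherical, since $\phi$ is injective. The chain complex $K$ of its universal cover is the mapping cone of $I-M$ on $\mathbb ZG\otimes_{\mathbb ZF}C_*(T)$, where $M=M_0\oplus M_1$. Write $d$ for the boundary map of $T$. The boundary of $K$ and a contraction over $\Lambda_u$ are
$$\partial=\begin{pmatrix}d&0\\ I-M&-d\end{pmatrix},\qquad\delta=\begin{pmatrix}0&\sum_{n\ge0}M^n\\0&0\end{pmatrix}.\tag{2}$$

Extend coefficients to $\mathbb R$. Fix $w\in\operatorname{Hom}(G,\mathbb R)$, and let $D$ be the derivation $g\mapsto w(g)g$, applied entrywise to matrices. Differentiating $\partial^2=0$ shows that $D\partial$ anticommutes with $\partial$.

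Let $\operatorname{Str}$ be the alternating sum of the traces in the various degrees, viewed as a function on conjugacy classes. It is defined over $\Lambda_v$, because $v$ is constant on each class. For matrices $U,V$ of degrees $j,-j$, we have $\operatorname{Str}(UV)=(-1)^j\operatorname{Str}(VU)$.

For $v\in C$, Lemma 4.1 provides a contraction $\delta$ of $\Lambda_v\otimes K$. Set
$$\eta(K,v)=\operatorname{Str}(\delta\,D\partial).$$

*Independence of $\delta$ and $v$.* The difference $\epsilon$ of two contractions anticommutes with $\partial$. So $\epsilon=\partial U-U\partial$, where $U=\delta\epsilon$. Since
$$\operatorname{Str}(\partial U\,D\partial)=-\operatorname{Str}(U\,(D\partial)\,\partial)=\operatorname{Str}(U\partial\,D\partial),$$
the function $\eta(K,v)$ does not depend on $\delta$. By Lemma 4.1 it is locally constant in $v$, and hence constant on $C$.

*Its value.* Take $v=u$ and use (2). Since $D\operatorname{tr}M_i^n=n\operatorname{tr}(M_i^{n-1}DM_i)$, we get
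$$\eta(K,v)(\kappa)=w(\kappa)\,\iota_f(\kappa)\qquad\text{for all }v\in C.\tag{3}$$
The left side is the trace of a matrix over $\Lambda_v$, and $u>0$ on the support of $\iota_f$. Taking $w=u$ proves part 2.

*Change of complex.* Let $K'$ be the complex of $f'$. Both $K$ and $K'$ are free resolutions of $\mathbb Z$. So there are matrices $a,b,\sigma,\sigma'$ over $\mathbb ZG$ with
$$a\partial'=\partial a,\quad b\partial=\partial'b,\quad ab=I-\partial\sigma-\sigma\partial,\quad ba=I-\partial'\sigma'-\sigma'\partial'.$$
Then $b\delta a+\sigma'$ contracts $\Lambda_v\otimes K'$. Differentiating $a\partial'=\partial a$ and multiplying by $b$ gives
$$a(D\partial')b=D\partial+\partial V-V\partial,\qquad\text{where }V=(Da)b+(D\partial)\sigma.$$
Also $\operatorname{Str}(\delta(\partial V-V\partial))=\operatorname{Str}((\delta\partial+\partial\delta)V)=\operatorname{Str}V$. Hence
$$\eta(K',v)-\eta(K,v)=\operatorname{Str}V+\operatorname{Str}(\sigma'D\partial'),$$
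and this has finite support.

By (3), $w\cdot(\iota_f-\iota_{f'})$ has finite support. Apply this with $w=u$ and with $w=u'$. These classes are positive on the supports of $\iota_f$ and $\iota_{f'}$ respectively, so part 1 follows. ∎

## 5. Proof of Theorem 3

Let $u,u'\in C$ be the classes of the two splittings. Primed symbols refer to $f'$.

### Step 1: matching the orbits

Let $\mathcal O$ and $\mathcal O'$ be the sets of conjugacy classes of isolated orbits of $f$ and $f'$. By Proposition 3.1(a), distinct isolated orbits have distinct classes, and $\iota_f=\pm1$ on $\mathcal O$.

By Proposition 4.2, all but finitely many $\kappa\in\mathcal O$ satisfy $\iota_{f'}(\kappa)=\pm1$. Such a $\kappa$ is the class of a power $(\gamma')^j$ of an orbit of $f'$. By Proposition 3.1(a), each $\gamma'$ arises from at most one $\kappa\in\mathcal O$. So, with finitely many exceptions, $\gamma'$ is isolated. Then $\iota_{f'}(\kappa)=\pm1/j$, which forces $j=1$.

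Thus $\mathcal O\smallsetminus\mathcal O'$ is finite. By symmetry, so is $\mathcal O'\smallsetminus\mathcal O$.

For exponential strata $E$ of $f$ and $E'$ of $f'$, write $E\sim E'$ if infinitely many classes in $\mathcal O\cap\mathcal O'$ are represented in both. Every exponential stratum is related to at least one on the other side. By symmetry, the theorem will follow once we show that each $E'$ is related to at most one $E$.

### Step 2: a subgroup attached to $E$

Let $\Delta$ be the smallest $f$-invariant subgraph containing $E$ and all vertices. The components of $\Delta$ that contain edges of $E$ are cyclically permuted by $f$. Let $\Delta_0$ be one of them and let $p$ be its period. Choose a component $Z$ of its preimage in $T$, with stabilizer $F_Z\le F$. Choose $g_0\in t^pF$ with $g_0(Z)\subset Z$.

The subgroup $B=\langle F_Z,g_0\rangle$ has a splitting with base $F_Z$ and stable letter $g_0$, represented by $f_0=f^p|_{\Delta_0}$. It is the fundamental group of a subcomplex $X_B\subset X$, namely the component of the mapping torus of $f|_\Delta$ that contains $\Delta_0$.

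Closed paths of $f_0$ are the closed paths of $f$ that start in $\Delta_0$. So each isolated orbit $\gamma$ in $E$ determines a conjugacy class $\hat\gamma$ of $B$, and Proposition 3.1(a) gives
$$\iota_{f_0}(\hat\gamma)=\pm1.\tag{4}$$

We claim that $v|_B\in\Sigma(B)$ for every $v\in C$. First, $v|_B\ne0$ by Proposition 4.2(2), because $E$ has infinitely many isolated orbits. So $H_0(X_B;\Lambda_v)=0$.

The long exact sequence now shows that the pair $(X,X_B)$ has $H_0=H_1=0$ over $\Lambda_v$. Its Euler characteristic is zero, so Lemma 4.1 gives $H_2(X,X_B;\Lambda_v)=0$. Hence $H_1(X_B;\Lambda_v)=0$. The Novikov ring of $(B,v|_B)$ is a direct summand of $\Lambda_v$ as a right $\mathbb ZB$-module, so the claim follows.

Since $C$ is connected, $u|_B$ and $u'|_B$ lie in the same component of $\Sigma(B)$.

### Step 3: if $E\sim E'$, every orbit of $E'$ has a positive power conjugate into $B$

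Write $u'(B)=q\mathbb Z$ with $q>0$. By Step 2, $B$ is an ascending HNN extension with finitely generated base $A\le\ker u'$ and stable letter $s$, where $u'(s)=q$.

The group $\ker u'$ is the increasing union of the subgroups $t'^iF't'^{-i}$. Replacing $F'$ by one of these changes no conjugacy class of an orbit. So we may assume $A\le F'$ and $s\in t'^qF'$. Then $s$ acts on $T'$, and $s(ax)=(s^{-1}as)\,s(x)$ for $a\in A$.

Choose an $A$-invariant subtree $Y\subset T'$ with finite quotient, and let $\pi\colon T'\to Y$ be the nearest-point retraction. Then $\pi\circ s$ induces a graph map $f_1$ of $A\backslash Y$ that represents the splitting $(A,s)$ of $B$.

Let $e$ be an edge of $Y$ over $E'$, and let $\omega$ be an infinite directed path in $E'$ starting at the image of $e$. The first $qn$ arrows of $\omega$ determine an occurrence $e_n(\omega)$ of an edge in the path $s^n(e)$. Call $(e,\omega)$ *trapped* if every $e_n(\omega)$ lies in $Y$. This condition is unchanged when $e$ is translated by $A$.

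Apply Proposition 4.2 to the group $B$ and the maps $f_0,f_1$. By (4), for all but finitely many isolated $\gamma$ in $E$, the class $\hat\gamma$ is represented by a closed path of $f_1$. Each of the finitely many vertex orbits of $f_1$ accounts for at most one $\gamma$, by Proposition 3.1(a). The remaining closed paths consist of edge arrows, and they project to closed paths of $f'$ with the same classes in $G$.

Since $E\sim E'$, infinitely many distinct isolated orbits of $E'$ arise as such projections. Repeating any one of them forever gives a trapped pair. As $A\backslash Y$ is finite, some edge $e$ has three distinct trapped paths $\omega_1,\omega_2,\omega_3$.

Choose $n$ so that the occurrences $e_n(\omega_i)$ are distinct, and number them in their order along $s^n(e)$. Let $\omega$ be **any** infinite path in $E'$ that shares its first $qn$ arrows with $\omega_2$. For $m\ge n$, the occurrence $e_m(\omega)$ lies between $e_m(\omega_1)$ and $e_m(\omega_3)$ along $s^m(e)$. By tautness, this path crosses the edge $e_m(\omega)$ exactly once. So that edge separates two edges of the subtree $Y$, and therefore lies in $Y$.

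Given an orbit $\gamma'$ of $E'$, choose such an $\omega$ that eventually repeats $\gamma'$. Since $A\backslash Y$ is finite, there are a large $m$, a positive multiple $l$ of the length of $\gamma'$, and $a\in A$ with $e_{m+l}(\omega)=a\,e_m(\omega)$. Then $s^la\in B$ fixes the cell $e_m(\omega)$, with orbit $\gamma'$. So $s^la$ is conjugate to a positive power of $\gamma'$.

### Step 4: conclusion

Suppose $E\sim E'$ and $E_2\sim E'$. By Step 3, some isolated orbit of $E_2$ has a positive power conjugate to an element $g_0^iag_0^{-j}$ of $B$, where $a\in F_Z$. Applying $u$ gives $i>j$. So this power is conjugate to $g_0^{i-j}a\in G^+$, which maps $Z$ into itself.

By Proposition 3.1(b), $E_2\subset\Delta$. That is, $E_2$ can be reached from $E$ in $\mathcal D_f$. By symmetry, $E$ can be reached from $E_2$. Hence $E=E_2$. ∎

## 6. Proofs of Theorems 1 and 2

Let $f$ be a taut representative of a splitting with class $u\in C$, and let $E$ be an exponential stratum. Let $W_E$ be the matrix over $\mathbb Z[H]$ that sums the unsigned labels of the arrows in $E$. The identity $\log\det=\operatorname{tr}\log$ gives the Euler product
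$$\theta_E=\det(I-W_E)=\prod_{\gamma\text{ orbit in }E}(1-[\gamma]),\tag{5}$$
where $[\gamma]$ is the image of $\gamma$ in $H$.

Let $\mathcal T_E$ be the set of classes that are positive on every orbit in $E$. It is the open convex cone cut out by the finitely many simple cycles, and $\mathcal T_E\subset\mathcal T(\theta_E)$.

**Lemma 6.1.** $C\subset\mathcal T_E$.

*Proof.* Suppose $v\in C$ and $v(\gamma)\le0$ for a simple cycle $\gamma$ in $E$. Choose an arrow of $E$ that is not on $\gamma$. Choose a closed path $\beta$ in $E$, based on $\gamma$, that uses this arrow exactly once. The paths $\gamma^n\beta$ are distinct orbits, and their $v$-values are bounded above. Almost all of them are isolated, which contradicts Proposition 4.2(2). ∎

### Normalizing factors

Suppose $Q$ has constant term $1$ and $\mathcal T(Q)\supset C$. For $v\in\mathcal T(Q)$, the $v$-lowest parts of the factors of $Q$ multiply to $1$. So each of them is a unit $\pm h$. This unit is locally constant in $v$, and hence constant.

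Consequently, each factor of $Q$ has a unique associate with constant term $1$ whose cone contains $C$, and this cone contains $\mathcal T(Q)$. We always use these associates. For such polynomials, the same argument gives $\mathcal T(Q_1Q_2)=\mathcal T(Q_1)\cap\mathcal T(Q_2)$.

Let $P_E$ be the product, with multiplicity, of those irreducible factors of $\theta_E$ that divide no $1-h$ with $h\ne1$. Each discarded factor is, up to sign, a cyclotomic polynomial in a monomial on which all of $\mathcal T_E$ is positive.

For a real class $v$, write $Q\langle v\rangle=\sum a_he^{-v(h)}$. Thus $Q^{(u)}(e^s)=Q\langle su\rangle$.

**Lemma 6.2.** *For $v\in\mathcal T_E$, the function $s\mapsto\theta_E\langle sv\rangle$ has a largest real zero $L_E(v)$, and $L_E(v)>0$. Moreover:*

1. *$L_E$ is real analytic and homogeneous of degree $-1$, the function $1/L_E$ is concave, and $L_E\to\infty$ at $\partial\mathcal T_E$.*
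2. *There is a unique irreducible factor $\Theta_E$ of $P_E$ with $\Theta_E\langle L_E(v)v\rangle=0$ for all $v\in\mathcal T_E$. It divides every $Q$ such that $Q\langle L_E(v)v\rangle=0$ on a nonempty open set of classes $v$.*
3. *$\mathcal T(\Theta_E)=\mathcal T_E$, and $|\Theta_E^{(v)}|=e^{L_E(v)}$ for integral $v\in\mathcal T_E$.*

*Proof.* Let $\Pi(v)$ be the logarithm of the spectral radius of $W_E\langle v\rangle$. It is real analytic, because the Perron–Frobenius eigenvalue is simple. We have
$$\Pi(v)=\lim_n\frac1n\log\sum_{\omega}e^{-v(\omega)},$$
where $\omega$ runs over paths of length $n$ in $E$. By Hölder's inequality, $\Pi$ is convex.

If $v\notin\mathcal T_E$, some simple cycle has weight at least $1$. Since $E$ has further arrows, strict monotonicity of the Perron–Frobenius eigenvalue gives $\Pi(v)>0$.

If $v\in\mathcal T_E$, there is $\varepsilon>0$ such that paths of length $n$ have $v$-value at least $\varepsilon n-O(1)$. So $\Pi(sv)\to-\infty$ as $s\to\infty$. By convexity, $s\mapsto\Pi(sv)$ has negative derivative. Since $\Pi(0)>0$, it has a unique zero, which is positive. This zero is the largest real zero of $\theta_E\langle sv\rangle$.

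(1) Homogeneity is clear, and the implicit function theorem gives analyticity. The set $\{1/L_E\ge1\}=\{\Pi\le0\}$ is convex, so the positive homogeneous function $1/L_E$ is concave. Suppose $v_n\to v\in\partial\mathcal T_E$ with $L_E(v_n)$ bounded. Then $\Pi(cv)=0$ for some $c\ge0$. This is impossible, because $cv\notin\mathcal T_E$.

(2) The set $\mathcal Z=\{\Pi=0\}=\{L_E(v)v:v\in\mathcal T_E\}$ is a connected real analytic hypersurface on which $\theta_E$ vanishes. So some irreducible factor $\Theta_E$ vanishes identically on $\mathcal Z$. The discarded cyclotomic factors have no zeros on $\mathcal Z$, so $\Theta_E\mid P_E$.

Let $b=\operatorname{rank}H$. If $Q$ is coprime to $\Theta_E$, their common zero set in $(\mathbb C^*)^b$ has complex dimension at most $b-2$, and is empty if $b=1$. Its real points therefore contain no $(b-1)$-manifold. So $Q$ cannot vanish on a nonempty open subset of $\mathcal Z$. This proves both divisibility and uniqueness.

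(3) We know that $\mathcal T_E\subset\mathcal T(\Theta_E)$. Each point of $\mathcal T(\Theta_E)$ has a neighbourhood on which $\Theta_E\langle sv\rangle\to1$ uniformly as $s\to\infty$. So $L_E$ is bounded on the part of that neighbourhood lying in $\mathcal T_E$. By (1), the convex set $\mathcal T(\Theta_E)$ misses $\partial\mathcal T_E$. Hence the two cones agree.

Finally, let $x$ be a root of $\Theta_E^{(v)}$. Then $1$ is an eigenvalue of a complex matrix whose entries are dominated in modulus by those of $W_E\langle(\log|x|)v\rangle$. So $\Pi((\log|x|)v)\ge0$, which gives $|x|\le e^{L_E(v)}$. By (2), $e^{L_E(v)}$ is itself a root. ∎

*Proof of Theorem 2.* The open cone $C$ contains the class of a splitting, and this splitting has a taut representative $f$. Take the polynomials $P_E$ and $\Theta_E$ of its exponential strata.

Let $f'$ be any other taut representative with class in $C$, and let $E'$ correspond to $E$ under Theorem 3. By Lemma 6.1, the Euler products (5) for $E$ and $E'$ converge in the same Novikov completion of $\mathbb Z[H]$. By Theorem 3, they differ in finitely many factors. So
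$$\theta_E\prod_j(1-h'_j)=\theta_{E'}\prod_i(1-h_i)$$
for finitely many elements $h_i,h_j'\ne1$. Unique factorization gives $P_E=P_{E'}$.

For $v\in C$, the number $L_E(v)$ is the largest real zero of $s\mapsto P_E\langle sv\rangle$. So $L_E=L_{E'}$ on $C$, and Lemma 6.2(2) gives $\Theta_E=\Theta_{E'}$. The list therefore depends only on $(G,C)$.

Every arrow of $f$ has $u$-value $1$. Hence $x^{|E|}\theta_E^{(u)}(x)$ is the characteristic polynomial of the transition matrix of $E$, and $L_E(u)=\log\lambda_E$. The discarded factors of $\theta_E$ specialize to products of cyclotomic polynomials, up to units. The same holds for $f'$ and its class. Together with Lemma 6.2, this proves the theorem. ∎

*Proof of Theorem 1.* If $k=0$, all stretch factors equal $1$ by Lemmas 2.1 and 2.2. Suppose $k\ge1$. By Theorem 2 and the same lemmas, every splitting with class $u\in C$ satisfies
$$\log\lambda(\phi)=\max_iL_i(u).$$

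The relatively closed sets $C_i=\{v\in C:L_i(v)=\max_jL_j(v)\}$ cover $C$. Let $J$ be the set of indices for which $C_i$ has nonempty interior. The union of the $C_i$ with $i\in J$ is closed and dense in $C$, so it equals $C$.

Define $\Theta$ to be the product of the distinct polynomials $\Theta_i$ with $i\in J$. On $\mathcal T(\Theta)=\bigcap_{i\in J}\mathcal T(\Theta_i)$, define $L=\max_{i\in J}L_i$. Parts (1)–(3) follow from Lemmas 6.1 and 6.2, since a minimum of concave functions is concave.

For (4), let $i\in J$. Then $Q\langle L_i(v)v\rangle=0$ on all rational rays in the interior of $C_i$. By continuity, this holds on the whole interior. Lemma 6.2(2) gives $\Theta_i\mid Q$. Distinct $\Theta_i$ are coprime, so $\Theta\mid Q$. ∎

## 7. Sharpness

If $v$ is positive on every orbit of $f$, then the series in (2) converges over $\Lambda_v$, so $v\in\Sigma(G)$. These classes form a convex set containing $u$. Hence they all lie in $C$.

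Consider the positive automorphism
$$\psi\colon\quad a\mapsto ab,\qquad b\mapsto ab^2cb,\qquad c\mapsto cb,$$
represented on the rose. In $H$ we have $b=1$ and $c=a^{-1}$. Putting $z=ta$, we find
$$W=t\begin{pmatrix}1&a&0\\1&1+2a&a\\0&a^{-1}&1\end{pmatrix},\qquad\det(I-W)=(1-t)(1-2t-2z+tz).$$
The simple cycles have classes $t,z,tz,t^2$. So the cone is $\{v(t)>0,\ v(z)>0\}$, and $L(v)=\ell(v(t),v(z))$, where $\ell=\ell(x,y)>0$ solves
$$(2-e^{-\ell x})(2-e^{-\ell y})=3.$$
Note that $\partial\ell/\partial y<0$.

**$L$ need not be differentiable.** Take the automorphism $\psi*\psi$ of $F_6$. Then $H$ has basis $t,z_1,z_2$. By Lemma 6.1 and the first paragraph of this section, $C$ is the positive octant. We obtain
$$\Theta=\prod_{i=1}^2(1-2t-2z_i+tz_i),\qquad L(v)=\ell\big(v(t),\min\{v(z_1),v(z_2)\}\big).$$
This function is not differentiable along the plane $v(z_1)=v(z_2)$.

**$C$ can be smaller than $\mathcal T(\Theta)$.** Extend $\psi$ to $F_4$ by $d\mapsto a^{-1}da$. This adds a cyclic stratum, whose orbit has class $t^2z^{-1}$. No positive power of this orbit is homologous to a positive power of another orbit. So $\iota_f$ is nonzero on all its positive powers, and Proposition 4.2(2) forces $v(t^2z^{-1})>0$ on $C$. Therefore
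$$C=\{0<v(z)<2v(t)\},\qquad\Theta=1-2t-2z+tz.$$
The function $L$ extends analytically across the wall $v(z)=2v(t)>0$ of $C$.
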